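\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\BB}{\mathcal B}
\newcommand{\XX}{\mathcal X}
\newcommand{\sI}{\mathsf I}
\newcommand{\sP}{\mathsf P}
\newcommand{\sG}{\mathsf G}

\begin{document}
\title{Failure of Scattering for Finite-energy Solutions\\ to the 3D Defocusing Energy Subcritical NLW}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing wave equation $\partial_t^2u-\Delta u=-|u|^{p-1}u$ in three space dimensions with $3<p<5$. Its finite-energy solutions are global, and they are known to scatter when the energy of the data decays fast enough at spatial infinity. We prove that finite energy alone is not sufficient. For every $p\in(3,5)$ and every $E>0$ we construct a real-valued, non-radial solution of energy $E$ that does not converge to any free wave in $\dot H^1\times L^2$. Along a sequence of times, a fixed fraction of its energy moves to zero frequency.
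\end{abstract}

\section{Introduction}

\subsection{Background}

Let $3<p<5$. We are interested in real-valued solutions of
\[
\left\{\begin{array}{ll}\partial_t^2u-\Delta u=-|u|^{p-1}u, &(x,t)\in\Rm^3\times\Rm;\\
(u,u_t)|_{t=0}=(u_0,u_1)\in(\dot H^1\cap L^{p+1})\times L^2.&\end{array}\right.\quad (CP1)
\]
Strichartz estimates and the conservation of
\[
E=\int_{\Rm^3}\Big(\frac12|\nabla u|^2+\frac12|u_t|^2+\frac1{p+1}|u|^{p+1}\Big)dx
\]
show that these solutions are global. A solution \emph{scatters} if it approaches a free wave in $\dot H^1\times L^2$ as $t\to+\infty$. For $p=5$ every finite-energy solution scatters, see Grillakis \cite{Gr} and Bahouri--Shatah \cite{BS}. Whether this remains true below the critical power is a basic question, recorded as open by Shen \cite{S2}. The energy space theory of Ginibre--Velo \cite{GV2} does not cover a pure subcritical power. Earlier answers to the question are of two kinds.

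\paragraph{Additional assumptions on the data} Scattering of well localized solutions goes back to Strauss \cite{St} and Ginibre--Velo \cite{GV1}. Later works assume that the initial energy density is integrable against $(1+|x|)^\kappa$. Yang \cite{Y} treats $\kappa>1$, and Shen \cite{S3} treats $\kappa>\frac{5-p}2$. For radial data, Shen's inward/outward energy method \cite{S1,S2} reaches $\kappa=\frac{5-p}{p+1}$, with the weight imposed on the inward energy only. For data in the critical Sobolev space we refer to Dodson \cite{D} and Dodson--Lawrie--Mendelson--Murphy \cite{DLMM}.

\paragraph{Scattering outside light cones} Without additional assumptions the following is known.

\begin{theorem}[Shen \cite{S4}; see \cite{S1} for the radial case]\label{exterior}
If $3<p<5$ and $u$ solves (CP1), then there is a finite-energy free wave $u_L$ such that
\[
\lim_{t\to+\infty}\int_{|x|>t+R}|\nabla_{x,t}(u-u_L)|^2dx=0\qquad\text{for every }R\in\Rm.
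\]
\end{theorem}

Thus scattering can fail only if some energy falls further and further behind the light cone. This energy is called \emph{retarded} in \cite{S1,S2}.

\subsection{Main Results}

We show that retarded energy does occur.

\begin{theorem}\label{main}
Let $3<p<5$. There is $c=c(p)>0$ such that for every $E>0$ the problem (CP1) has a real-valued solution $u$ of energy $E$ with the following properties.
\begin{itemize}
\item[(a)] The solution does not scatter. Every finite-energy free wave $u_L$ satisfies
\[
\limsup_{t\to+\infty}\|\partial_tu(t)-\partial_tu_L(t)\|_{L^2}^2\ge cE.
\]
\item[(b)] There are times $t_n\to+\infty$ and numbers $\Omega_n=t_n^{-\frac{p-3}2+o(1)}$ such that
\[
\int_{|\xi|\le\Omega_n}|\widehat{\partial_tu}(\xi,t_n)|^2d\xi\ge cE.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The solution is not radial, and the proof uses this in an essential way. We do not decide the finite-energy problem for radial data, and we make no claim about data in the critical Sobolev space.
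\end{remark}

\subsection{The idea}

\paragraph{A cascade to low frequencies} The energy is carried by two wave trains that travel almost in the $x_3$ direction. In the $n$-th stage of the evolution they have frequency $\omega_n\approx2^{-n}$ and contain $N_n$ oscillations, where $N_n\to\infty$ subexponentially. We act on the trains by thin waves, called \emph{pumps}, that travel in the opposite direction. One pump meets all $N_n$ oscillations, so its energy can be as small as $N_n^{-c}$. Pumps deflect and refocus the trains, and they divide the frequency by three through a cubic resonance. To keep $N_n$ large, we delay one train by its own length and mix the two, which doubles the length of both. The small losses are replaced by incoming waves of summable energy.

\paragraph{Smoothing the nonlinearity} We need this picture to high order, but $|u|^{p-1}u$ is not smooth. We therefore add a weak wave of much higher frequency, the \emph{dither}. The other waves only see an average of the nonlinearity over the values of the dither, and this average is smooth.

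\paragraph{From approximate to exact solutions} The cascade is unstable, and we do not estimate its linearization. Instead we add very small incoming waves whose interaction with the dither produces any prescribed low-frequency force. A fixed-point argument chooses them so as to cancel the low frequencies of the linearized term wherever its coefficient is large. The rest is perturbative.

\paragraph{Sources} The expansions are those of weakly nonlinear geometric optics \cite{JMR}. Bragg coupling \cite{Ko} and quasi-phase matching \cite{ABDP} come from optics, the doubling rule is Golay's \cite{Go}, and dithering comes from control engineering \cite{ZS}. Low-frequency forces are produced from fast oscillations in geometric control \cite{AS} and in convex integration \cite{DS}. Resonant cascades towards high frequencies were constructed for other equations in \cite{CKSTT,Ch}.

\subsection{The Structure of This Paper}

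Section 2 fixes the parameters and proves linear estimates. Section 3 describes the geometry of the cascade, and Section 4 solves the averaged equation to high order. Section 5 constructs the dither and the control waves. Theorem \ref{main} is proved in Section 6.

\section{Preliminary Results}

\subsection{Notations}

Put $f(u)=|u|^{p-1}u$, $\gamma=\frac2{p-1}$ and $\mu=1-\gamma$. The condition $3<p<5$ means $0<\mu<\frac12$.

\paragraph{Null coordinates} Let $\tau=\frac{t-x_3}2$, $s=\frac{t+x_3}2$, $y=(x_1,x_2)$ and $z=(\tau,s,y)$, so that $\Box=\partial_\tau\partial_s-\Delta_y$. We work in $\{\tau\ge0\}$. A solution with trace $g$ on $\{\tau=0\}$ has energy flux
\[
\mathcal E(g)=\iint\Big(\frac12|\partial_sg|^2+\frac12|\nabla_yg|^2+\frac1{p+1}|g|^{p+1}\Big)ds\,dy.
\]
The equation is invariant under translations, under the null rotations $z\mapsto(\tau-\frac12\nu\cdot y+\frac14|\nu|^2s,\,s,\,y-\nu s)$, and under
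\[
u(\tau,s,y)=L^{-\gamma}u'\big(\omega\tau,\ s/(\omega L^2),\ y/L\big).
\]
We call $u'$ the function $u$ \emph{in the units} $(\omega,L)$. On returning to the original units, the last two terms of $\mathcal E$ are multiplied by $\omega L^{2\mu}$, and the first by $\omega L^{2\mu}(\omega L)^{-2}$.

\paragraph{Inversion} Given $W>0$ and $y_*\in\Rm^2$, put
\begin{equation}\label{inv}
\ell=1+\frac\tau W,\qquad\tilde\tau=\frac\tau\ell,\qquad\tilde s=s-\frac{|y-y_*|^2}{4W\ell},\qquad\tilde y=y_*+\frac{y-y_*}\ell.
\end{equation}
Then $0\le\tilde\tau<W$ and $\Box(\ell^{-1}\tilde u)=\ell^{-3}(\partial_{\tilde\tau}\partial_{\tilde s}-\Delta_{\tilde y})\tilde u$. The curves on which $(\tilde s,\tilde y)$ is constant are null rays, and $\partial_{\tilde y}=\ell\partial_y+\frac{y-y_*}{2W}\partial_s$.

\paragraph{Parameters} Fix a large integer $m$. For $n\ge n_0$ we define, usually omitting the index $n$,
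\begin{gather*}
Q=e^{n^{0.9}},\quad A=Q^{-1},\quad\rho=Q^{1/10},\quad\Xi=Q^{10},\quad d=Q^{-15},\quad S=Q^{2m-1},\\
Z=n^{2/3},\qquad M=e^{n^{0.95}},\qquad T_n=2^n.
\end{gather*}
Let $\omega_n$ be the largest integer power of $3$ such that $N:=\omega_nT_n\le\Xi^2S$. Then $q_n=\omega_{n-1}/\omega_n\in\{1,3\}$, and no two consecutive $q_n$ equal $1$. Define $L_n$ and $\Gamma_n$ by
\begin{equation}\label{norm}
\omega_nL_n^{2\mu}A^2N=1,\qquad\Gamma_n=\omega_nL_n=2^{(\frac1{2\mu}-1)n+o(n)}.
\end{equation}
Since $\mu<\frac12$, both $L_n$ and $\Gamma_n$ grow geometrically, in the sense that $x_{n'}\le C2^{-c(n-n')}x_n$ for $n'\le n$. The units $(\omega_n,L_n)$ are the \emph{units of stage $n$}. We also use
\[
N\ll\Lambda_0\ll W\ll\Lambda\ll J\ll\lambda,\qquad\eps_n=\lambda^{-100},
\]
where each number in the chain is a large fixed power of the preceding one. We choose first $m$, then a constant $K$ in Section 3, then these powers, then the number of terms in the expansions, and finally $n_0$.

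A quantity is \emph{tame} if it is at most $Q^{o(1)}$. For example, $n^C$ and $e^{CZ}$ are tame. Fixed cut-off functions are built from $e^{-1/x}$, so that $|\partial^\alpha\chi|\le C_\alpha\chi\,(1+|\log\chi|)^{C_\alpha}$.

\subsection{Linear Estimates}

All sources are supported in $\{\tau\ge0,\,s\ge0\}$, and $\Box^{-1}$ is the retarded, positivity preserving, solution operator
\begin{equation}\label{kernel}
\Box^{-1}F(z)=\frac1{4\pi}\iint_{s'<s}F\Big(\tau-\frac{|y-y'|^2}{4(s-s')},s',y'\Big)\frac{dy'ds'}{s-s'}.
\end{equation}
Lebesgue norms are taken in space-time unless stated otherwise. The norm
\[
\|h\|_{\BB}=\|h\|_{2(p-1)}+\Big(\int_{\Rm^2}\|h(\tau,s,y+e)-h\|_4^2\,\frac{de}{|e|^{2+2\mu}}\Big)^{1/2}
\]
is the same in all units, and $\||h|\|_\BB\le\|h\|_\BB$. A \emph{box} of radius $r_B=r$ is a set
\[
B=\{|y-y_0-\nu s|\le r,\ 0\le\tau\le\Theta_1,\ 0\le s\le\Theta_2\},\qquad l_B:=\log\big(2+r^{-2}\Theta_2(\Theta_1+|\nu|^2\Theta_2)\big).
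\]

We use three standard facts. Free waves with data in $\dot H^{1/2}\times\dot H^{-1/2}$ belong to $L^4$, and those with data in $\dot H^1\times L^2$ belong to $L^8$ \cite{GV3}. If $\phi\in L^2(\Rm^2)$ has frequency $2^j\ge1$, then $\|e^{is\Delta}\phi\|_{L^2(\Rm\times\{|y|\le1\})}\lesssim2^{-j/2}\|\phi\|_2$ \cite{CS}. An operator bounded from $L^a_t$ to $L^b_t$, $a<b$, remains bounded after retarded truncation \cite{CK}.

\begin{lemma}\label{box}
Let $B$ be a box of radius $r$.
\begin{itemize}
\item[(a)] $\Box^{-1}1_B\lesssim r^2l_B$, and the same holds for the advanced solution.
\item[(b)] If $F$ is supported in $B$, then $\|\Box^{-1}F\|_4+r^\mu\|\Box^{-1}F\|_\BB\lesssim r\,l_B^{1/2}\|F\|_2$.
\item[(c)] $\|\Box^{-1}F\|_4+r^{-1}l_B^{-1/2}\|\Box^{-1}F\|_{L^2(B)}\lesssim\|F\|_{4/3}$.
\item[(d)] $\|\Box^{-1}H^p\|_\BB\lesssim\|H\|_\BB^p$ for $H\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
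By the symmetries we may assume that $B=\{|y|\le1,\ 0\le\tau,s\le\Theta\}$ with $\Theta\ge2$. Then \eqref{kernel} is at most $C\int_0^\Theta\min(\Theta,1/s)\,ds$ for $F=1_B$, which proves (a).

Write a free wave as $u=\int e^{i\omega\tau}e^{-is\Delta/\omega}\phi_\omega\,d\omega$. The square of its $\dot H^{1/2}\times\dot H^{-1/2}$ norm $\|u\|$ is a constant times $\int|\omega|\|\phi_\omega\|_2^2d\omega$. The dispersive estimate and $TT^*$ give
\[
\int_0^\Theta\|e^{-is\Delta/\omega}\phi\|^2_{L^2(|y|\le1)}ds\lesssim|\omega|\log(2+\Theta/|\omega|)\|\phi\|_2^2.
\]
We use Plancherel in $\tau$ for $|\omega|\ge1/\Theta$, and Minkowski and Cauchy--Schwarz for $|\omega|\le1/\Theta$. This gives $\|u\|_{L^2(B)}\lesssim l_B^{1/2}\|u\|$.

Let $P_j$ project to frequency $2^j$ in $y$. Local smoothing gives $\|P_ju\|_{L^2(B)}\lesssim2^{-j/2}\|u\|$ for $j\ge0$. Moreover $\|P_ju\|_{2(p-1)}\lesssim2^{j\mu}\|u\|$. Indeed, the Littlewood--Paley inequality in $\tau$ reduces this to one dyadic range of $\omega$. After a change of units the wave has unit frequency, and the $L^4$ estimate and Bernstein's inequality apply. Duality and retarded truncation now give (c) and
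\[
\|P_j\Box^{-1}F\|_4+2^{-j\mu}\|P_j\Box^{-1}F\|_{2(p-1)}\lesssim\|P_jF\|_{4/3}.
\]
If $F$ is supported in $B$, the right side may be replaced by $l_B^{1/2}\min(1,2^{-j/2})\|F\|_2$. Summing in $j$ proves (b), because $0<\mu<\frac12$. Finally, a difference of $H^p$ in $y$ is bounded in $L^{4/3}$ by $C\|H\|_{2(p-1)}^{p-1}$ times the $L^4$ norm of the difference of $H$. This gives (d).
\end{proof}

In Section 3 we shall fix a weight
\begin{equation}\label{weight}
\mm=\sum_Bc_Br_B^{-2}1_B,\qquad\eps_0:=\sum_B(c_Bl_B)^{1/2}\ll1.
\end{equation}
Put $\|h\|_\XX=\|h\|_4+\|\mm^{1/2}h\|_2$. This norm is multiplied by $L^\mu$ on returning from the units $(\omega,L)$. We measure sources by
\[
[F]=\|\Box^{-1}F\|_\XX+\|\Box^{-1}F\|_\BB,
\]
and write $[F]_n$ when the units of stage $n$ are used. Lemma \ref{box} and Schur's test give
\begin{gather}
\|\Box^{-1}(\mm h)\|_\XX\lesssim\eps_0\|h\|_\XX,\qquad\|\Box^{-1}F\|_\XX\lesssim\|F\|_{4/3},\label{lin1}\\
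[F]\lesssim r_Bl_B^{1/2}\|F\|_2\quad\text{if $F$ is supported in $B$ and $r_B\ge1$}.\label{lin2}
\end{gather}

\begin{lemma}\label{weak}
Let $F$ be supported in $\{|z|\le\Theta\}$, $\Theta\ge2$, and let $\mm\lesssim1$ in the future of its support. Then $[F]\lesssim\Theta^C\|F\|_2^{1-c}\|F\|_{H^{-1}(\Rm^4)}^c$, where $C,c>0$ depend only on $p$.
\end{lemma}

\begin{proof}
Let $h=\Box^{-1}F$. On $\{t\le10\Theta\}$ the energy and Strichartz estimates give $\|h\|_{H^1}+\|h\|_8+\||D_x|^{1/2}h\|_4\lesssim\Theta^C\|F\|_2$, and duality gives $\|h\|_2\lesssim\Theta^C\|F\|_{H^{-1}}$. Since $2(p-1)<8$ and $\mu<\frac12$, interpolation bounds this part of $h$. It also bounds its $H^{1/2+\mu}$ norm. For $t\ge3\Theta$ the function $h$ is a free wave with compactly supported data, whose norms of order $\frac12$ and $\frac12+\mu$ are therefore controlled. The estimates for free waves above finish the proof.
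\end{proof}

\subsection{The Averaged Nonlinearity}

Let $\beta_0$ be a smooth probability density, positive exactly on $(1,2)$. Since $p\ne3$, there is $\beta_1\in C_c^\infty(1,2)$ with
\[
\int\beta_1\,d\alpha=\int\alpha^{p-1}\beta_1\,d\alpha=0,\qquad\int\alpha^2\beta_1\,d\alpha=1.
\]
For $\delta\ge0$ and $j=0,1$ we put
\[
f_j(v)=f_j(v;\delta)=\frac1{2\pi}\int\!\!\int_0^{2\pi}f(v+\delta\alpha\cos\theta)\,\beta_j(\alpha)\,d\theta\,d\alpha.
\]
The variable $\alpha\cos\theta$ has the smooth density $\pi^{-1}\int_{\alpha>|x|}\beta_j(\alpha)(\alpha^2-x^2)^{-1/2}d\alpha$. Hence $f_j$ is odd in $v$, smooth for $(v,\delta)\ne0$, and homogeneous of degree $p$. In particular
\begin{equation}\label{symbol}
|\partial_{v,\delta}^\alpha f_j|\lesssim_\alpha(|v|+\delta)^{p-|\alpha|}.
\end{equation}
The choice of $\beta_1$ and Taylor's formula give
\begin{equation}\label{f1}
f_1'(0)=0,\qquad f_1'(v)\simeq\delta^2|v|^{p-3}\quad\text{for }|v|\gg\delta.
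\end{equation}

\section{The Geometry of the Cascade}

\subsection{Beams}

We use the units of stage $n$. A \emph{beam} has a straight axis $y_i(s)$ of slope $\nu_i$, a delay $\tau_i(s)$ with $\tau_i'=|\nu_i|^2/4$, and a width $w(s)=w_0\langle(s-s_0)/w_0^2\rangle$ with waist at $s_0$. Put
\[
\phi=\tau-\tau_i-\frac12\nu_i\cdot(y-y_i)-\frac{w'}{4w}|y-y_i|^2,\qquad X=\frac\phi N,\qquad Y=\frac{y-y_i}w.
\]
The wave on the beam is $Aw^{-1}b(s,\phi,X,Y)$, where the profile $b(s,\theta,X,Y)$ changes sign under $\theta\mapsto\theta+\pi$. With $\partial=\partial_\theta+N^{-1}\partial_X$, a direct calculation gives
\begin{equation}\label{beam}
\Box(w^{-1}b)=w^{-3}\Big(w^2\partial_s\partial-\Delta_Y-\frac14|Y|^2\partial^2\Big)b.
\end{equation}
If $N^{-1}\partial_X$ is omitted, each harmonic in $\theta$ solves a harmonic oscillator equation in the time $\int w^{-2}ds\le\pi$. Each beam has a \emph{window}, which is an interval of values of $X$. Its \emph{region} is the set where $|Y|\le\rho$ and $X$ lies in the window at distance at least $n^{-11}$ from its ends.

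\subsection{The Two Channels}

There are two polygonal paths in $(s,y)$, the \emph{channels}. Their corners lie over the same values of $s$, the \emph{stations}. The intervals between stations are \emph{legs}, and each channel has one beam for each leg. Stage $n$ consists of the following legs.
\begin{itemize}
\item A short leg from the inlet $\sI_n$ to a station $\sI'_n$. It has length $2/Q$ and a waist of width $1$ in the middle.
\item A sequence of $2m$ long legs ending at a station $\sP_n$. The widths at the stations are $1,Q,\dots,Q^m,\dots,Q,1$. Each leg has its waist at its narrower end, which determines its length. The total length is $\simeq S$.
\item A short leg from $\sP_n$ to $\sP'_n$, like the first one. Its midpoint is called $\sG_n$.
\item A second sequence of $2m$ long legs ending at $\sI_{n+1}$, in which the last width is $L_{n+1}/L_n\simeq1$.
\end{itemize}

Both channels have the same coordinate $y_2(s)$. It is convex, and its slope increases by $\Xi/w$ at a station of width $w$. In the original units these increments are summable by \eqref{norm}, and we let the limiting slope be zero. The slope in stage $n$ is then negative and of size $\simeq\Xi$.

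The coordinate $y_1(s)$ has corners only at $\sI,\sI',\sP'$. From $\sI_n$ to $\sI_n'$ the two channels, which lie on opposite sides of $y_1=0$, move away from it with slope $\pm K\Xi$. From $\sI_n'$ to $\sP_n'$ they follow lines that cross $y_1=0$ at $\sG_n$. From $\sP_n'$ to $\sI_{n+1}$ they move away from $y_1=0$ again. We choose their positions at $\sI_{n+1}$ so that, in the original units, $\frac14\int|y_1'|^2ds$ between $\sG_n$ and $\sG_{n+1}$ equals $T_n$ for one channel and $2T_n$ for the other. This is possible by continuity. Since $N\simeq\Xi^2S$, the slopes outside the leg $\sI\sI'$ have size $\simeq\Xi$, uniformly in $K$.

Windows are passed on at the stations. By construction two windows of original length $T_{n-1}$ arrive at $\sG_n$ side by side. From there on both channels use their union, of length $T_n$. In the first stage we put $\sI$ at $s=2S$, $y=(\pm\Xi S,0)$, with windows at $\tau\simeq N$ that arrive at $\sG$ in this way. At all stations of stage $n$ we then have $s\simeq S$, $|y|\lesssim\Xi S$, and $\tau\simeq N$ in the windows.

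A \emph{vertex} is a corner of a channel, the crossing point at $\sG_n$, or, if $q_n=3$, the midpoint of a leg $\sI_n\sI_n'$ of a channel. A vertex of the last kind is a \emph{crystal} and lies on one beam. The others are \emph{couplers} and lie on two beams. There is no coupler at the very first inlet. The \emph{frame} of a vertex of width $w$ has units $(\omega_n,wL_n)$, the vertex at $s=y=0$, and the mean slope of its beams equal to zero. We choose the origin of $\tau$ so that, near the vertex, the original plane $\{\tau=0\}$ and the windows lie in $0\le\tau\le CN$. In this frame the two beams of a coupler have opposite slopes of size $\simeq\Xi$, and the amplitude $A$ becomes
\begin{equation}\label{a}
a=Aw^{-\mu}\ge Q^{-1-m\mu}.
\end{equation}
The set $|s|\le3d$ is the \emph{layer} of the vertex. The larger set $|s|\le C\rho/\Xi$, restricted to $|y|\le C\rho$ and $\tau\le CN$, is its \emph{crossing zone}.

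Each beam starts in the layer at the beginning of its leg and is continued to $s=+\infty$. A beam starting at $\sI_n$ is also continued backwards over a length $K^{-3/2}S$. We call this part the \emph{feed}. Its delay drops by $\simeq K^{1/2}N$, so its earlier half lies in $\{\tau<0\}$ if $K$ is large. The formula for $\phi$ shows that the other beam regions lie in $\{\tau>0\}$.

\begin{lemma}\label{apart}
Let $\rho_i$ be the value of $\rho$ in the stage of beam $i$. Two different beams satisfy
\[
|y_i(s)-y_{i'}(s)|\ge100(\rho_iw_i(s)+\rho_{i'}w_{i'}(s)),
\]
with two exceptions. The first is the crossing zone of a common vertex. The second is the crossing near $\sG_n$ of the two continued beams of a long leg between $\sI_n'$ and $\sP_n$. In both cases the widths are comparable, and in the second case the regions are disjoint.
\end{lemma}

\begin{proof}
In the original units let station $k$ have position $s^k$, width $w^k$ and slope increment $\alpha^k=\Xi/(\omega w^k)$. We have $s^{k+1}-s^k\gtrsim Q^{-1}\omega\max(w^k,w^{k+1})^2$. A beam through station $k$ has width at most $2w^k+CQ|s-s^k|/(\omega w^k)$.

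First ignore the feeds. If two beams start at stations $l<l'$, their $y_2$ coordinates differ by $\sum_{l<k\le l'}\alpha^k(s-s^k)$. If $l'\ge l+2$, the terms $k=l+1$ and $k=l'-1$ exceed the respective widths by a factor $c\,\Xi Q^{-2}$. If $l'=l+1$, the single term suffices outside the crossing zones, and inside them different channels are separated in $y_1$.

The two beams of one leg are separated in $y_1$ by $\gtrsim\Xi|s-\sG_n|$, in the units of stage $n$, and $|w'|\lesssim1$. This leaves only the stated exceptions. In the second one we have $w\lesssim S$ and $|s-\sG_n|\lesssim\rho w/\Xi$. The two phases then differ from their relative position at $\sG_n$ by $O(\rho\Xi S)=O(\rho N/\Xi)$. Since the windows are side by side, the regions are disjoint.

Finally consider a feed at distance $\sigma\le K^{-3/2}S$ before its inlet. Its width is $\lesssim1+\sigma$. It is displaced from its channel by $\simeq K\Xi\sigma$ in $y_1$ and by $O(\Xi\sigma)$ in $y_2$. Beams of this channel that start at the preceding $\sP'$ or later are displaced only in $y_2$, by the amounts found above. All other beams are at distance $\gtrsim\Xi S$. This gives the inequality for large $K$.
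\end{proof}

Let $s_n$ be the midpoint of the last leg of stage $n-1$ on which the width increases to $Q^m$, and let $s_{n_0}=S$ in the units of stage $n_0$. \emph{Slab $n$} is the set $s_n\le s\le s_{n+1}$. Statements about it use the units of stage $n$. Put
\[
R(s,y)=\min_i\big(\rho_iw_i(s)+|y-y_i(s)|\big),
\]
where $i$ runs over the $O(n)$ beams present at $s$. To prevent jumps, on the earlier half of a feed we add to its term $\Xi^2$ times the distance from the midpoint of the feed. In the first slab we also include the term $N+|y|$. Then $R$ changes by a bounded factor when $y$ moves by $cR$ and $s$ by $cR/(\Xi^2+|y|/s)$. Every beam satisfies $|y_i|\lesssim K\Xi s$ and $w_i\gtrsim s/S$ in its own units. Hence $R\gtrsim1+|y|/N$ in slab $n$. By Lemma \ref{apart}, $R\simeq\rho_iw_i$ in the region of beam $i$.

By a partition of unity we fix a smooth $\delta(s,y)\ge0$ which, in slab $n$, vanishes for $|y|\ge2M$ and satisfies
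\begin{equation}\label{delta}
\delta\simeq\frac{\rho A}R\quad(|y|\le cM),\qquad|\partial_y^\alpha\partial_s^j\delta|\lesssim\frac{\rho A\,(\Xi^2+|y|/s)^j}{R^{1+|\alpha|+j}}.
\end{equation}
We then modify $\delta$ by a bounded factor near each vertex, so that $\delta=a$ in the crossing zone, in the frame of the vertex. The bounds on $y$ derivatives persist, and each $s$ derivative of the modification costs at most $N^2$. From now on $f_0$ and $f_1$ are formed with this function $\delta$.

\subsection{Pump Regions}

In the frame of a vertex we use \eqref{inv} with $y_*=-30\rho e$. Here $e=(1,1)/\sqrt2$ if the vertex has $y_1\ge0$ in the original coordinates, and $e=(-1,1)/\sqrt2$ otherwise. The \emph{pump region} of the vertex is $\{\tau\ge0,\ |\tilde s|\le d,\ |\tilde y|\le3\rho\}$. It stays at the vertex while $\tau\ll W$ and then spreads in the direction $e$.

\begin{lemma}\label{pumpregion}
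The pump regions are pairwise disjoint. A pump region meets beam regions only in the crossing zone of its vertex. In the frame of the vertex, $R\simeq\rho\ell$ on the pump region.
\end{lemma}

\begin{proof}
Take two vertices and use the units of the later stage. Their pump regions consist of rays $y=y_0+\beta(\tau-\tau_0)$, $s=s_0+\frac14\beta\cdot(y-y_0)$, where $s_0$ lies in the layer, $|y_0|+|\tau_0|\lesssim N$ and $|\beta|\le N/W$. If two rays meet, then $|\beta-\beta'|\tau\lesssim N$, and hence $|s_0-s_0'|\lesssim N^2/W$. So the vertices have the same $s$ coordinate. But then their rays move apart in $y_1$.

For $\ell\le2$ the pump region lies in $|y|\le40\rho$, and Lemma \ref{apart} applies. For $\ell\ge2$ we have $|s|\le d+C\rho^2\ell/W$. The point is therefore within $34\rho\ell$ of its channel, and at least $6\rho\ell$ above it in $y_2$. By convexity no axis lies above the channel, so $R\simeq\rho\ell$. A beam region containing the point would have $\rho_iw_i\ge6\rho\ell$. Such a beam is wider than the current beam of the channel and too close to it for Lemma \ref{apart}.
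\end{proof}

In its own stage units, the part $|y|\le r$ of a beam or pump region has volume at most $\Lambda^Cr^3$ and lies in $\tau,s\le\Lambda^Cr$, for $r\ge1$. Summing \eqref{lin2} over dyadic $r$, we find for sources supported in such a region that
\begin{equation}\label{decay}
|F|\le\langle y\rangle^{-3}\quad\Longrightarrow\quad[F1_{|y|\ge r}]_n\le\Lambda^C\langle r\rangle^{-1/3}.
\end{equation}
We also record that $s\le|y|$ on the part $|y|\ge M^{1/2}$. The unit of length of the slab containing $s$ is $\lesssim s^{1-c}$ by \eqref{norm}. Thus this part lies in $|y|\ge\Lambda_0$ in the units of whichever slab contains it. In particular $\delta^{p-1}\le|y|^{-2}$ there.

\section{The Averaged Equation}

In this section we solve $\Box v+f_0(v)=0$ to high order.

\subsection{The Leading Terms}

At a vertex, in its frame, we place the pump $\ell^{-1}P\cos\zeta$, where
\begin{gather*}
P=U\,\mathsf g(\tilde s/d)\,\chi(\tilde y/\rho)\Big(1+\frac12\cos(q\vartheta+\vartheta_0)\Big)^{\frac1{p-1}},\qquad\vartheta=(\phi_1-\phi_2)\big|_{s=0,\,y=\tilde y},\\
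\zeta=k\tilde s,\qquad k=\xi W,\qquad\xi=\Xi^4U^p\Phi/a,\qquad\Phi=c_1dU^{p-1}.
\end{gather*}
Here $\chi=1$ on the disc of radius $2$, $\chi$ is supported in the disc of radius $3$, $\mathsf g$ is supported in $[-1,1]$, and $c_1$ is the mean of $f'(\cos\zeta)$. The phases $\phi_1,\phi_2$ of the two beams are normalized by $\partial_\tau\phi_j=1$. At $\sI_n$ we take $q=q_n$, so that the incoming profile is a function of $q\phi_1$. At the other couplers $q=1$. At a crystal the last factor of $P$ is omitted. Additive constants in the phases play no role and are not recorded.

Let $b$ be tame and independent of $\zeta$. Taylor's formula for $P\gg a\langle b\rangle$, and \eqref{symbol} otherwise, give the following formula for the mean in $\zeta$:
\begin{equation}\label{mean}
\begin{gathered}
da^{-1}\langle f_0(P\cos\zeta+ab)\rangle_\zeta=\mathcal N(b)+O(Q^{-1})\,b,\\
\mathcal N(b)=c_1dP^{p-1}b+da^2P^{p-3}(c_2b^3+c_3b),
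\end{gathered}
\end{equation}
where $c_2=\frac16\langle f'''(\cos\zeta)\rangle_\zeta>0$. The expansion may be differentiated in $b$.

The \emph{model problem} is as follows. Along a beam we solve the oscillator equation from \eqref{beam}, with its transverse part multiplied by a cut-off that vanishes for $|s|\le2d$ at each of its vertices and equals $1$ outside the layers. For $|s|\le2d$ we put $x=s/d$ and solve, for each fixed $(X,Y)$,
\begin{equation}\label{model}
\partial_x\partial_\theta b_j+\Pi_j\mathcal N\big(b_1(\theta_1)+b_2(\theta_2)\big)=0.
\end{equation}
In this equation $\vartheta=\theta_1-\theta_2$ and $\chi=1$, and $\Pi_j$ keeps the Fourier modes that depend on $\theta_j$ alone.

\paragraph{Couplers} Take $\int\mathsf g^{p-1}=1$ and $\Phi=4q\varphi$. Then $U\simeq d^{-1/(p-1)}$, so the second term of $\mathcal N$ is $O(Q^{-1})$, and we drop it from \eqref{model}. Apart from a constant phase, the pair of $q$-th harmonics is multiplied by
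\begin{equation}\label{matrix}
\begin{pmatrix}\cos\varphi&ie^{i\vartheta_0}\sin\varphi\\ ie^{-i\vartheta_0}\sin\varphi&\cos\varphi\end{pmatrix}.
\end{equation}
The other positive harmonics only acquire constant phases. We take $\varphi=\pi/4$ at $\sG_n$, $\cos\varphi=1/Z$ at $\sI_n$, and $\varphi=\pi/2$ at all other couplers.

\paragraph{Crystals} Here $a=A$, and we define $U$ by $dA^2U^{p-3}=Z$. Then $Q\le\Phi\le Q^C$. In the variable $x'=\int\mathsf g^{p-1}dx$ equation \eqref{model} reads
\begin{equation}\label{crystal}
\partial_{x'}\partial_\theta b+\Phi b+Z\mathsf g^{-2}(c_2b^3+c_3b)=0.
\end{equation}
It commutes with translations in $\theta$ and conserves $\|\partial_\theta b\|_{L^2}$, which bounds $\|b\|_{L^\infty}$. Also $\int\mathsf g^{-2}dx'=\int\mathsf g^{p-3}dx\lesssim1$. For data bounded in $H^1$, Gronwall's inequality therefore bounds the flow and all its derivatives by $e^{CZ}$ in every Sobolev norm. These bounds are tame.

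\begin{lemma}\label{divide}
There are an angle $\varphi_0=O(1/Z)$ and a function $\mathsf g$, each of whose derivatives costs a factor $O(\Phi)$, such that \eqref{crystal} carries
\[
b_*(\theta)=\sqrt2\Big(\sin\varphi_0\cos\theta+\frac13\cos\varphi_0\cos3\theta\Big)
\]
to $\sqrt2\cos(\theta+\mathrm{const})+O(Q^{-c})$.
\end{lemma}

\begin{proof}
Take a fixed bump $\mathsf g_0$ supported in $[-\frac12,\frac12]$ and regard it as a function of its own variable $x'$. Take a small fixed bump $\mathsf k(x')\ge0$ supported where $\mathsf g_0>0$. We put
\[
\mathsf g^{-2}=\mathsf g_0^{-2}+2\mathsf k\cos\Big(\frac83\Phi x'+\psi(x')\Big)
\]
and recover $x$ from $dx=\mathsf g^{1-p}dx'$. Insert $b=2\,\mathrm{Re}\sum_{j=1,3}\sigma_je^{i\Phi x'/j+ij\theta}$. The terms that do not oscillate with $\Phi$ cancel if
\[
\sigma_1'=iZ\big(V_1\sigma_1+3c_2\mathsf ke^{i\psi}\sigma_3\bar\sigma_1^2\big),\qquad3\sigma_3'=iZ\big(V_3\sigma_3+c_2\mathsf ke^{-i\psi}\sigma_1^3\big),
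\]
where the real functions $V_j$ depend only on $x'$, $|\sigma_1|$, $|\sigma_3|$. The harmonics $5,7,9$ receive no such terms, because their detunings $\frac73-\frac15$, $-\frac13-\frac15$, $\frac53-\frac17$, $1-\frac19$ differ from $0$ and $\pm\frac83$.

Choose $\psi=3\arg\sigma_1-\arg\sigma_3-\frac\pi2$. The system is then solved by
\[
|\sigma_1|=\frac{\sin\varphi}{\sqrt2},\qquad|\sigma_3|=\frac{\cos\varphi}{3\sqrt2},\qquad\cot\varphi(x')=\frac{c_2Z}2\int_{x'}^\infty\mathsf k,\qquad(\arg\sigma_j)'=\frac{ZV_j}j,
\]
with initial arguments zero. The angle $\varphi$ increases from $\varphi_0=O(1/Z)$ to $\pi/2$. The primitives of the oscillating terms are $O(Z^C\Phi^{-c})$. To see this, integrate by parts where $\mathsf g_0\ge\Phi^{-c}$ and use $\mathsf g_0^{-2}dx'=\mathsf g_0^{p-3}dx$ elsewhere. Gronwall's inequality gives the lemma.
\end{proof}

When $q_n=1$ there is no crystal, and we put $b_*=\sqrt2\cos\theta$.

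\paragraph{The profiles} We prescribe the profile that leaves each inlet and solve the model problem forwards up to the next inlet. The beams that start at other stations vanish before their first layer. At an inlet, the incoming profile and the prescribed outgoing profile determine the profile on the feed, because the diagonal entry $1/Z$ of \eqref{matrix} is nonzero. We continue it backwards along the feed.

\begin{lemma}\label{leading}
The prescribed profiles can be chosen with tame derivatives so that for $n>n_0$ the feeds contain only the harmonics $\pm1,\pm3$ and have norm $O(1/Z)$ in $L^2(d\theta\,dX\,dY)$. Just before $\sI_n'$ the profile is
\begin{equation}\label{ideal}
\sqrt2\,\eta(X)\mathsf p(Y)\cos\big(\theta+\Theta(X)\big)+O(n^{-5})\quad\text{in }L^2_{X,Y}H^1_\theta.
\end{equation}
Here $\eta,\mathsf p,\Theta$ have tame derivatives, and $\eta,\mathsf p$ are cut-offs of the window and of the unit disc.
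\end{lemma}

\begin{proof}
Choose $\eta$ and a radial $\mathsf p$ that equal $1$ except within $2n^{-10}$ of the boundary, and vanish within $n^{-10}$ of it. We show by induction that in each channel the profile entering $\sI_{n+1}$ is
\begin{equation}\label{arrive}
1_{\rm window}(X)1_{|Y|\le1}\cos(\theta+\Theta_n(X))+O(n^{-5})\quad\text{in }L^2_{X,Y}H^1_\theta.
\end{equation}
Here $\Theta_{n_0-1}=0$. On the two halves of the window, $\Theta_n$ equals the two functions $\Theta_{n-1}/q_n$ plus constants.

Choose these constants modulo $2\pi$ so that the mean on each half lies in $[-\pi,\pi]$. At least every second $q_n$ is $3$, so the oscillation of $\Theta_n$ on a dyadic subinterval of generation $j$ is $O(3^{-j/2})$. Take $j\simeq\log n$ and smooth out the jumps. We obtain a function $\Theta_n^*$ whose derivatives are bounded by powers of $n$, with $|\Theta_n^*-\Theta_n|\le n^{-10}$ outside a set of measure $n^{-10}$.

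At the exit of $\sI_n$ we prescribe $\eta\,\mathsf p\,b_*(\theta+\Theta^*_{n-1}/q_n)$. Lemma \ref{divide} where $\eta\mathsf p=1$, and the conservation law elsewhere, give \eqref{ideal}. A long leg takes oscillator time $\frac\pi2+O(1/Q)$, so it acts on the first harmonic as a Fourier transform, up to $O(Q^{-c})$ and a constant phase. An even number of them reproduces the radial function $\mathsf p$. The couplers with $\varphi=\pi/2$ pass the first harmonic to the next beam. The coupler at $\sG_n$ gives both beams both windows, with the factor $1/\sqrt2$. All these maps are linear contractions in $L^2_{X,Y}H^1_\theta$. This proves \eqref{arrive}.

By \eqref{norm}, $AL_n^\mu=\omega_n^{-1}T_n^{-1/2}$. In the normalization of the next stage, the cosine in \eqref{arrive} thus becomes $\frac{\sqrt2}q\cos(q\theta+\Theta_n)$. Choose $\vartheta_0$ so that the part transferred by \eqref{matrix} acquires no extra phase. It then differs from the prescribed $q$-th harmonic by $O(Z^{-2}+n^{-5})$. Dividing by $\cos\varphi=1/Z$, we see that the $q$-th harmonic of the feed is $O(1/Z)$. If $q=3$, the first harmonic of $b_*$ passes straight through the coupler, and it is also $O(1/Z)$.
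\end{proof}

\subsection{Corrections of Higher Order}

\begin{proposition}\label{approx}
There is a smooth function $v$ on $\{\tau\ge0\}$, supported in the beam and pump regions, with the following properties.
\begin{itemize}
\item[(a)] $\Box v+f_0(v)=\sum_nE_n$, where $E_n$ is supported in $\{s\ge s_n\}$ and $[E_n]_n\le\eps_n^2$.
\item[(b)] Its beam profiles differ from those of Lemma \ref{leading} by $O(Q^{-c})$.
\item[(c)] In slab $n$ we have $|v|\le N^2/\langle y\rangle$, and $|\nabla_zv|\le M^C$ for $|y|\le M$. On the part $|y|\le100\Lambda_0$ the function $v$ vanishes for $\tau\ge\Lambda$ and satisfies $|\partial^\alpha v|\lesssim_\alpha\Lambda^{1+|\alpha|}$. There $|v|/\delta$ is tame outside the pump regions.
\item[(d)] $\mathcal E(v|_{\tau=0})\lesssim1$.
\end{itemize}
\end{proposition}

\begin{proof}
We first cut off the nonlinearity smoothly where $s\ge M^{1/2}$ on a beam and where $\ell\ge M^{1/2}$ on a pump region. Starting from the leading terms, we add corrections of three kinds.
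\begin{itemize}
\item \emph{Beam terms} $Aw^{-1}b$.
\item \emph{Pump terms} $\ell^{-1}V(\tilde\tau,\tilde s,\tilde y,\vartheta,\zeta)$, which change sign under $\zeta\mapsto\zeta+\pi$.
\item \emph{Mixed terms} in the crossing zones. They are functions of $(\tau/N,s,y,\theta_1,\theta_2,\zeta)$, evaluated at $\theta_j=\phi_j$.
\end{itemize}
A profile is said to be $O(\epsilon)$ if all its derivatives in the transverse variable, in the angles other than $\zeta$, and in $X$ are bounded by tame multiples of $\epsilon$. For beam terms we require this with every weight $\langle Y\rangle^j$, and for mixed terms with every weight $\langle Y_1\rangle^j\langle Y_2\rangle^j$. In a crossing zone $\tau/N$ counts as $X$, and each $s$ derivative may cost $\Phi/d$. Every other derivative may cost $N^3$.

\emph{Composition.} By \eqref{delta} and Lemma \ref{apart}, a beam term with profile $O(1)$ is at most a tame multiple of $\delta$. The $Y$ derivatives of $\log\delta$ are bounded on its region, and $w^2\delta^{p-1}\le Q^{-1}$. On a pump region we have $\delta\gtrsim a/\ell$ and $\ell^2\delta^{p-1}\le1$. The $\tilde y$ derivatives of $\log\delta$ are bounded there by Lemma \ref{pumpregion}, \eqref{delta} and the formula for $\partial_{\tilde y}$. All corrections below will also be tame multiples of $\delta$ at most. Finally, by the choice of cut-offs, a derivative of $P\cos\zeta$ in variables other than $\zeta$ is at most $|P\cos\zeta|+a$ times the permitted cost. Hence \eqref{symbol} and the chain rule show that composition with $f_0$ or $f_0'$ respects the rules above. In particular $f_0'=O(\Phi/d)$ in a layer and $\ell^2f_0'=O(U^{p-1})$ on a pump region.

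\emph{Splitting the residual.} Outside the crossing zones only one wave is present, by Lemmas \ref{apart} and \ref{pumpregion}. In a layer we have
\begin{equation}\label{match}
\phi_1-\phi_2-\vartheta=O(d\,\Xi Q\rho)=O(Q^{-3}),
\end{equation}
with the same bound for derivatives measured as above. So $\vartheta$ and $\theta_1-\theta_2$ are interchangeable variables. Expand the residual in a crossing zone in the modes $e^{i(j_1\theta_1+j_2\theta_2+l\zeta)}$. As $f_0$ is odd, $j_1+j_2+l$ is always odd. There are four cases:
\[
\begin{array}{ll}
\text{beam part: }l=0,\ j_1j_2=0;&\text{pump part: }j_1+j_2=0;\\[2pt]
\text{first mixed part: }l=0,\ j_1j_2\ne0;\quad&\text{second mixed part: }l\ne0,\ j_1+j_2\ne0.
\end{array}
\]
A mode with $j_1+j_2\ne0$ vanishes if the beams do. Outside the layer, a mode with $j_i\neq0$ vanishes if beam $i$ does. This gives the required decay in the variables $Y$.

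We say that the residual has \emph{order} $\epsilon$ if the following hold. Its beam part is $Aw^{-3}O(\epsilon/d)$ in the layers and $Aw^{-3}O(\epsilon)$ elsewhere. Its mixed parts are $O(\epsilon a\Phi/d)$. Its pump part is $\ell^{-3}O(\epsilon\,\Xi^3U^p)$. For the leading terms the mixed and pump parts have order $1$, and the beam part has order $Q^{-c}$ by \eqref{beam}, \eqref{mean} and \eqref{match}. We alternate the following two steps, in all stages simultaneously.

\emph{Step 1: mixed and pump parts of order $\epsilon$.} The first mixed part occurs only at couplers, where $\Phi\simeq1$. On these modes $\Box$ equals $\mathsf q\,\partial_{\theta_1}\partial_{\theta_2}$ plus terms of size $O(1/d)$, where $\mathsf q=|\nabla_y\phi_1-\nabla_y\phi_2|^2\simeq\Xi^2$. Inverting the main term gives a correction $O(\epsilon aQ^{-5})$ and a relative error $O(Q^{-5})$.

On the second mixed part we invert $k(\partial_{\theta_1}+\partial_{\theta_2})\partial_\zeta$. The phase $\zeta$ is exactly null, so no term $\partial_\zeta^2$ occurs. The other terms containing $\partial_\zeta$ have size $O(k/N)$, and those without it have size at most $Q^C$. The correction is $O(\epsilon a\Phi/(dk))$ and the relative error is $O(1/N)$.

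On the pump part we invert $k\partial_{\tilde\tau}\partial_\zeta$, with zero data at $\tilde\tau=0$. Since $\tilde\tau<W$, the correction is $O(\epsilon\,\Xi^3U^p/\xi)=O(\epsilon a/(\Xi\Phi))$. The terms $\partial_{\tilde\tau}\partial_{\tilde s}$, $\Delta_{\tilde y}$ and $\ell^2f_0'$ give relative errors $O(N^3/k)$, $O(\Xi^2/\xi)$ and $O(U^{p-1}/\xi)$.

All three corrections are $O(\epsilon aQ^{-5}/\Phi)$. Their effect on the nonlinearity therefore has order $\epsilon Q^{-5}$.

\emph{Step 2: a beam part of order $\epsilon$.} We solve the model problem, linearized at the leading profiles, with minus this part as a source. The boundary conditions are as before, with zero prescribed at the exit of each inlet. The oscillator flow preserves our bounds, a stage contains boundedly many vertices, and the factors $Z$ and $e^{CZ}$ are tame. Hence the solution is $O(\epsilon)$. We cut it off to $|Y|\le\rho$, as we do with the leading profiles. This costs less than any power of $Q^{-1}$. The new beam residual comes from the terms with $N^{-1}\partial_X$, from $w^2f_0'$ outside the layers, from the transverse terms omitted in the layers, and from the errors in \eqref{mean}, \eqref{match} and the linearization. Each has order $\epsilon Q^{-c}$. The new mixed and pump parts have order $\epsilon$, and the next Step 1 removes them.

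Each cycle gains a fixed power of $Q$. It enlarges the supports in $X$ by $O(\Xi^2/N)$ at most. After finitely many cycles \eqref{decay} gives (a) for the truncated nonlinearity. The part of $f_0(v)$ that was cut off lies in $|y|\ge M^{1/2}$ and is at most $\Lambda^C|y|^{-3}$. By \eqref{decay} it contributes $\Lambda^CM^{-1/6}\ll\eps_n^2$. This proves (a) and (b).

Part (c) follows from the bounds on the profiles. Note that a wave of an earlier stage $n'$ meets the part $|y|\le r$ of slab $n$ only if $\Gamma_n/\Gamma_{n'}\lesssim r$, and then all ratios of units are at most $r^C$.

Only feeds and pumps meet $\{\tau=0\}$. The term $|\partial_sv|^2$ of $\mathcal E$ carries the factor $\Gamma_n^{-2}$ and is exponentially small. On a feed of slope $\nu$ we have $|\nabla_y\phi|\simeq|\nu|$ and $ds\,dy\simeq N|\nu|^{-2}w^2dX\,dY$. By \eqref{norm} and Lemma \ref{leading} its flux is $O(Z^{-2})=O(n^{-4/3})$, except that it is $O(1)$ in the first stage. In the frame of a vertex the pump has flux at most $Q^C\xi^2\le Q^{C'}a^{-2}$, and the conversion factor is $(a^2N)^{-1}$. The exponent $C'$ does not depend on $m$. By \eqref{a} the flux of the pump is at most
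\[
Q^{C'}a^{-4}N^{-1}\le Q^{C'-2m(1-2\mu)}\le Q^{-1}
\]
if $m$ is large. Summing over $n$ proves (d).
\end{proof}

\section{The Dither and the Control Waves}

The linearized equation is not perturbative on the set
\[
\mathcal O_n=\{z\text{ in slab }n:\ |y|\le\Lambda_0,\ |v|\ge Q^{1/10}\delta\}.
\]
By Proposition \ref{approx} this set lies in the pump regions and in $\{\tau\le\Lambda\}$. Choose a cut-off $\chi_n(s,y)$ equal to $1$ on $\mathcal O_n$, supported in $|y|\le2\Lambda_0$ and at distance at least $1$ from the ends of the slab.

\subsection{Control Waves}

On the cube $[-\pi\Lambda,\pi\Lambda]^4$ we use the orthogonal basis $e^{i\varpi\cdot z}$, where $\varpi\in\Lambda^{-1}((\mathbb Z+\frac12)\times\mathbb Z^3)$. Let $\varpi_l=(\varpi_l^\tau,\varpi_l')$, $1\le l\le l_{\max}\le J^5$, list the frequencies with $|\varpi|\le J$ and $\varpi^\tau>0$. For each $l$ take the coordinates \eqref{inv} with
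\[
W'=\lambda^{3/2}\ \text{ in place of }W,\qquad k_l=l\lambda^2,\qquad y_*=-2W'(\varpi_l^\tau/k_l)^{1/2}(0,1).
\]
Put $\Psi_l=k_l\tilde s$ and $\psi_l=\Psi_l|_{\tau=0}$. Since $\partial_\tau\Psi_l=k_l|y-y_*|^2/(2W'\ell)^2$, we have
\begin{equation}\label{beat}
\Psi_l-\psi_l=\varpi_l^\tau\tau+O(J^C\lambda^{-1/2})\qquad\text{for }|z|\lesssim\Lambda.
\end{equation}
Let $\eps'=(\lambda\eps_n)^{1/2}$ and define, in slab $n$,
\[
\mathcal G(s,y)=2\eps'\chi_n\sum_l\cos\psi_l.
\]

\begin{lemma}\label{control}
Let $\mathbf c=(c_{n,l})$ be complex numbers with $|c_{n,l}|\le J\eps_n$, and put
\[
\mathcal F_n(\mathbf c)=\chi_n^2f_1'(v)\,\mathrm{Re}\sum_lc_{n,l}e^{i\varpi_l\cdot z}.
\]
There is a smooth function $v^\sharp=\sum v_n^\sharp$, affine in $\mathbf c$, such that $\bar v=v+v^\sharp$ satisfies
\[
\Box\bar v+f_0(\bar v)+\mathcal Gf_1(\bar v)=\sum_n\big(\mathcal F_n(\mathbf c)+E_n\big),\qquad[E_n]_n=o(\eps_n),
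\]
uniformly in $\mathbf c$, with $E_n$ supported in $\{s\ge s_n\}$. In the units of stage $n$ we have $|v_n^\sharp|+|\nabla_zv_n^\sharp|\le\lambda^{-40}/\langle y\rangle$.
\end{lemma}

\begin{proof}
We take $v_n^\sharp=\mathrm{Re}\sum_l\ell^{-1}e^{i\Psi_l}a_l$, and we want $(\Box+f_0'(v))v_n^\sharp=-\mathcal Gf_1(v)$, with the source restricted to slab $n$. This holds if
\begin{gather*}
ik_l\partial_{\tilde\tau}a_l+(\partial_{\tilde\tau}\partial_{\tilde s}-\Delta_{\tilde y})a_l+\ell^2f_0'(v)a_l=-2\eps'\ell^3\chi_ne^{i(\psi_l-\Psi_l)}f_1(v).
\end{gather*}
We prescribe $a_l|_{\tau=0}=(c_{n,l}/\eps')\chi_ne^{i\varpi_l'\cdot(s,y)}$ and cut off $f_0'$ for $\ell\ge M^{1/2}$.

The rays from the support of $\chi_n$ move in a thin sector around the direction $(0,1)$. Beams have axes below the channels, and pumps move in the directions $(\pm1,1)$. So $v=0$ and $R\simeq|y|$ on these rays once $|y|\ge100\Lambda_0$. As in Lemma \ref{pumpregion}, rays of different stages do not meet. By Proposition \ref{approx}(c) and \eqref{delta}, the coefficient $\ell^2f_0'(v)$ is at most $J$, and each derivative in $(\tilde s,\tilde y)$ of the coefficient, the source or the data costs at most $CJ$. We solve by successive integrations of $ik_l\partial_{\tilde\tau}$. Each one gains $J^CW'/k_l\le J^C\lambda^{-1/2}$, so finitely many make the error as small a power of $\lambda$ as we wish. The source is supported in $\tau\le\Lambda$. Hence $|a_l|\le J^C(\eps_n/\lambda)^{1/2}$, and
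\begin{equation}\label{frozen}
a_l-a_l|_{\tau=0}=O(J^C\lambda^{-2}\eps')\qquad\text{along the rays, for }\tau\le\Lambda.
\end{equation}
This gives the stated pointwise bound.

Where $v\ne0$ on the support of $v_n^\sharp$ we have $|z|\lesssim\Lambda$, and the remaining terms are $\mathcal Gf_1'(v)v_n^\sharp+O(J^C\eps_n/\lambda)$. By \eqref{beat} and \eqref{frozen}, the product equals $\mathcal F_n(\mathbf c)+O(J^C\lambda^{-1/2}\eps_n)$ plus terms with a factor $e^{i(\psi_l+\psi_{l'})}$ or $e^{i(\psi_l-\psi_{l'})}$, $l\ne l'$. These terms have size $J^C\eps_n$ and frequency at least $\lambda^2$ in $s$. By \eqref{lin2} and Lemma \ref{weak} all errors contribute $O(J^C\lambda^{-c}\eps_n)$.

Where $v=0$, oddness and \eqref{f1} show that the remaining terms are $O(|v_n^\sharp|^3)=O(\eps_n^{3/2}\ell^{-3})$. The part of the support with $\ell$ in a dyadic range has radius at most $\lambda\ell$ and volume at most $\lambda^2\ell^3$. By \eqref{lin2} these terms contribute $O(\lambda^3\eps_n^{3/2})$. In the same way the cut-off of $f_0'$ contributes $\lambda^CM^{-1/6}$.
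\end{proof}

\subsection{The Dither}

We now replace $f_0+\mathcal Gf_1$ by $f$. The dither remains on the channels for a very long time, so we solve its profile equation exactly. For a function $F(y,\theta)$ write $|F|_\theta=\|F(y,\cdot)\|_{H^1(\mathbb T)}$.

\begin{lemma}\label{profile}
Fix $s$ in slab $n$ and write $R=R(s,y)$. Let $D_0(y)$ be supported in $|y|\le2M$, with $|\partial^\alpha D_0|\lesssim\rho AR^{-1-|\alpha|}$ for $|\alpha|\le10$. Then the problem
\[
\partial_t\partial_\theta\mathbf D-\Delta_y\mathbf D+f(\mathbf D)=0,\qquad\mathbf D|_{t=0}=D_0\cos\theta
\]
has a unique solution for $t\ge0$ that changes sign under $\theta\mapsto\theta+\pi$ and satisfies, with $\eta=Q^{-4/5}$,
\begin{equation}\label{Dbound}
\|\mathbf D(t)\|_{H^3(\Rm^2\times\mathbb T)}\le\eta,\qquad|\mathbf D|_\theta\le\frac\eta{R+\sqrt t},\qquad|\nabla_y\mathbf D|_\theta\le\frac\eta{\langle t\rangle}.
\end{equation}
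\end{lemma}

\begin{proof}
A Whitney decomposition writes $D_0$ as $O(n\log M)$ bumps of radius $r\simeq R(y_0)$, centre $y_0$ and height $\rho A/r$. The free Schr\"odinger evolution of such a bump is $\lesssim\rho A(r+|y-y_0|+t/r)^{-1}$, and its gradient is $\lesssim\rho A/\langle t\rangle$. So the linear solution satisfies \eqref{Dbound} with $\eta/2$.

The Duhamel term is $-\int_0^t\mathcal S(t-t')f(\mathbf D(t'))\,dt'$, where
\[
\mathcal S(t)F=\partial_\theta^{-1}e^{t\partial_\theta^{-1}\Delta}F=\frac1{4\pi t}\int F\Big(y',\theta-\frac{|y-y'|^2}{4t}\Big)dy'.
\]
This formula, an integration by parts in $|y-y'|$, and Sobolev embedding give respectively
\begin{gather*}
|\mathcal S(t)F|_\theta\lesssim\frac1t\int|F|_\theta\,dy',\qquad|\mathcal S(t)F|_\theta\lesssim\int\frac{|\nabla F|_\theta}{|y-y'|}dy',\\
|\mathcal S(t)F|_\theta+|\nabla\mathcal S(t)F|_\theta\lesssim\|F\|_{H^3}.
\end{gather*}
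Suppose that $\mathbf D$ satisfies \eqref{Dbound}, and let $F=f(\mathbf D)$. Since $f\in C^3$, Moser's estimate gives $\|F\|_{H^3}\lesssim\eta^p\langle t\rangle^{-(p-1)/2}$. This is integrable in $t$ because $p>3$. Also $|F|_\theta\lesssim|\mathbf D|_\theta^p$ and $|\nabla F|_\theta\lesssim|\mathbf D|_\theta^{p-1}|\nabla\mathbf D|_\theta$. As $R$ is a minimum of $O(n)$ distance functions, and $R(y)\le R(y')+|y-y'|$, we have
\[
\int\Big(1+\frac{R(y)}{|y-y'|}\Big)\big(R(y')+\sqrt t\big)^{1-p}dy'\lesssim n\langle t\rangle^{-(p-3)/2}.
\]
The second bound for $\mathcal S$ now shows that the Duhamel term is $\lesssim n\eta^p/R$. We use the first bound for $t-t'\ge1$ and the third for $t-t'\le1$. They show that it is $\lesssim n\eta^p\langle t\rangle^{-1/2}$ and that its gradient is $\lesssim n\eta^p\langle t\rangle^{-1}$. Thus the Duhamel map preserves \eqref{Dbound}, and it is a contraction in $L^\infty_tL^2$.
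\end{proof}

Let $M_1=e^{n^{0.97}}$. Take the $M_1^{-1}$-periodic function of $s$ that increases on each period and has distribution $\beta_0$. Set it equal to zero within $2/M_1$ of the ends of slab $n$ and outside the slab, and mollify it at scale $M_1^{-2}$. Call the result $\alpha_0(s)$. For small $\mathcal G$ let $\mathcal T_{\mathcal G}$ be the increasing map that carries $\beta_0$ to $\beta_0+\mathcal G\beta_1$. It is the identity outside a compact subset of $(1,2)$ and depends smoothly on $\mathcal G$. Put
\[
D_0(s,y)=\delta(s,y)\,\mathcal T_{\mathcal G(s,y)}(\alpha_0(s)).
\]
The $y$ derivatives of $\mathcal G$ of order at most $10$ are $O(\lambda^{-38})$. Hence Lemma \ref{profile} gives a solution $\mathbf D(t,y,\theta;s)$. Let $\varkappa=\Gamma_n^{1/2}$, and use \eqref{inv} with $W=\varkappa$ and $y_*=0$. In the units of stage $n$ we define
\[
D_n=\chi(\varkappa^{-0.4}\tilde y)\,\mathbf D(\tau/\varkappa,y,\varkappa s;\tilde s),\qquad D=\sum_nD_n.
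\]

\begin{proposition}\label{full}
The function $u_a=v+v^\sharp+D$ satisfies $\mathcal E(u_a|_{\tau=0})\lesssim1$ and
\[
\Box u_a+f(u_a)=\sum_n\big(\mathcal F_n(\mathbf c)+E_n\big),\qquad[E_n]_n=o(\eps_n),
\]
uniformly in $\mathbf c$, with $E_n$ supported in $\{s\ge s_n\}$. The weight \eqref{weight} can be chosen independently of $\mathbf c$ so that
\begin{itemize}
\item[(i)] $\eps_0\to0$ as $n_0\to\infty$, and $|u_a|^{p-1}\lesssim\mm$ outside $\bigcup\mathcal O_n$;
\item[(ii)] in the units of stage $n$, $\mm\lesssim1$ for $s\ge s_n$ and $\mm\ge\Lambda^{-1}$ on $\mathcal O_n$;
\item[(iii)] every box $B$ lies in a set $\{s\le s_{n+1}\}$ with $L_n\lesssim r_B$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The weight.} For each $n$, in the units of stage $n$, we use two families of boxes with dyadic $r$:
\begin{align*}
&\{|y|\le2r,\ s\le r,\ \tau\le\varkappa r^2\},&&r\ge\Lambda_0,&&c_B=r^{-(p-3)/2};\\
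&\{|y-y_i(s)|\le r,\ s\le2s_{n+1},\ \tau\le\varkappa\Lambda_0^2\},&&1\le r\le2\Lambda_0,&&c_B=Q^{-1}.
\end{align*}
Here $y_i$ runs over the axes present in slab $n$ and the line $y=0$. These boxes depend only on the geometry, and $l_B\lesssim n+\log r$. So $\eps_0\to0$, and (ii), (iii) follow from \eqref{norm}. For $|y|\le\Lambda_0$, outside $\mathcal O_n$, we have $|\bar v|\lesssim Q^{-4/5}/R$, and $|D_n|\lesssim Q^{-4/5}/(R+\sqrt{\tau/\varkappa})$ by \eqref{Dbound}. For $|y|\ge\Lambda_0$ all terms are $\lesssim N^2/|y|$. On the support of $D_n$ we have
\begin{equation}\label{drift}
0\le s-\tilde s\lesssim\varkappa^{-0.6}|y|.
\end{equation}
Since $p>3$ and $\Lambda_0$ is a large power of $N$, these bounds give (i).

\emph{The supports of the $D_n$ are disjoint.} Suppose that $D_{n'}$ and $D_n$, $n'<n$, share a point. In the units of stage $n$ let $W_{n'}$ be the inversion parameter of $D_{n'}$. Their variables $\tilde s$ then satisfy
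\[
\tilde s_n-\tilde s_{n'}\le\frac{|y|}{\tau+W_{n'}}\cdot\frac{\varkappa_n|y|}{\tau+\varkappa_n}\lesssim\varkappa_{n'}^{-0.6}\frac{\Gamma_{n'}}{\Gamma_n}\varkappa_n^{0.4}\lesssim\varkappa_n^{-0.2}.
\]
This is impossible, because $\alpha_0$ vanishes within $1/M_1$ of the ends of the slab.

\emph{The equation for $D_n$.} Write $\mathbf D=\ell^{-1}\tilde{\mathbf D}(t/\ell,\,y/\ell,\,\theta-|y|^2/(4\ell))$ with $\ell=1+t$. Then $\tilde{\mathbf D}$ solves the profile equation on $0\le\tilde t<1$ with the nonlinearity $\ell^{3-p}f$. By \eqref{Dbound},
\[
\int_0^1\ell^{3-p}\|\tilde{\mathbf D}\|_\infty^{p-1}d\tilde t=\int_0^\infty\|\mathbf D\|_\infty^{p-1}dt\le1.
\]
Energy estimates therefore give
\[
\|\langle\tilde y\rangle^j\partial_{\tilde y,\theta}^\alpha\tilde{\mathbf D}\|_{L^2}\le e^{o(n)}\quad(j+|\alpha|\le3),\qquad\|\partial_s\tilde{\mathbf D}\|_{H^2}\le e^{o(n)},
\]
where $s$ is the parameter. Indeed, the data satisfy these bounds, the term of highest order has the integrable coefficient just found, and the other terms are controlled by induction and interpolation. The residual of $D_n$ is $\ell^{-3}$ times
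\[
\varkappa^{-1}\chi\,\partial_s\partial_{\tilde t}\tilde{\mathbf D}-[\Delta,\chi]\tilde{\mathbf D}+\ell^{3-p}\big(f(\chi\tilde{\mathbf D})-\chi f(\tilde{\mathbf D})\big).
\]
The last two terms live where $|\tilde y|\ge\varkappa^{0.4}$. Using $\|F\|_{L^\infty_\theta}^2\lesssim\|F\|_{L^2_\theta}\|F\|_{H^1_\theta}$, we see that all three are at most $e^{o(n)}\varkappa^{-1}$ in $L^2_{\tilde y}L^\infty_\theta$. On a dyadic range of $\ell$, the residual thus has $L^2$ norm $e^{o(n)}\varkappa^{-1/2}\ell^{-3/2}$ and lies in a box of radius $C\varkappa^{0.4}\ell$. By \eqref{lin2},
\[
[\Box D_n+f(D_n)]_n\le e^{o(n)}\varkappa^{-0.1}\le e^{-cn}.
\]

\emph{Averaging.} In view of Lemma \ref{control} it remains to estimate
\[
F=f(\bar v+D)-f(D)-f_0(\bar v)-\mathcal Gf_1(\bar v),
\]
which vanishes where $\bar v$ does. Consider the part of slab $n$ with $|y|\le M$. There $\tau\le M^C$ on the support of $\bar v$, and $\bar v,\delta,\mathcal G$ have Lipschitz norm at most $M^C$. Earlier dithers are absent by \eqref{drift}, and
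\begin{equation}\label{Dnear}
D=D_0(s,y)\cos\varkappa s+O(e^{-cn}).
\end{equation}
We average first over the period of $\cos\varkappa s$ and then over that of $\alpha_0$. By the definitions of $f_0,f_1$ and $\mathcal T_{\mathcal G}$, and since $f$ is odd, the resulting mean of $F$ is zero. So this part of $F$ is at most $M^C$ in $L^2$ and at most $M^CM_1^{-1/2}$ in $H^{-1}$. By Lemma \ref{weak} it contributes $M^CM_1^{-c}=o(\eps_n)$. On the rest of the support of $\bar v$ we have $|F|\lesssim|y|^{-2}|\bar v|$. We assign each wave to its own stage and use \eqref{decay}, or its analogue for $v^\sharp$. The contribution is $\lambda^CM^{-c}$.

\emph{The flux.} By \eqref{norm} and \eqref{delta}, the flux of $D_n$ is at most
\[
Q^{o(1)}\rho^2S/N+e^{o(n)}\varkappa^2\Gamma_n^{-2}\le Q^{-1}.
\]
The flux of $v_n^\sharp$ is at most $\lambda^{-1}$. Together with Proposition \ref{approx}(d) this finishes the proof.
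\end{proof}

\section{Proof of Main Theorem}

\subsection{An Exact Solution in the Half-space}

We look for $u=u_a+h$. Fix a small constant $\eps_*>0$. Let $\mathcal K$ be the set of pairs $(h,\mathbf c)$ such that $|c_{n,l}|\le J\eps_n$, the function $h$ is supported in $\{\tau\ge0,\ s\ge s_{n_0}\}$, and, in the original units,
\begin{gather}
\|h1_{s\le s_{n+1}}\|_\XX\le\eps_nL_n^\mu\quad\text{for all }n,\label{K1}\\
|h|\le H\quad\text{for some $H$ with }\|H\|_\BB\le\eps_*.\label{K2}
\end{gather}
This set is convex. It is closed for the topology of $L^1_{\rm loc}$ in $h$ and the product topology in $\mathbf c$.

Let $(h,\mathbf c)\in\mathcal K$. In the units of stage $n$ let $h^\circ$ be $h$ truncated to $[-\Lambda,\Lambda]$, and put
\[
F_n=1_{\mathcal O_n}\big(f(u_a+h^\circ)-f(u_a)\big),\qquad G_n=F_n/f_1'(v),
\]
with $G_n=0$ outside $\mathcal O_n$. By \eqref{f1}, \eqref{K1} and Proposition \ref{full}(ii) we have $\|G_n\|_2\le\Lambda^C\eps_n$, with $C$ independent of $J$. Let $\Pi$ be the projection to the frequencies $|\varpi|\le J$ on the cube of Section 5.1. We define new coefficients by
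\[
\mathrm{Re}\sum_lc'_{n,l}e^{i\varpi_l\cdot z}=-\Pi G_n.
\]
Then $|c'_{n,l}|\le J\eps_n$, and
\[
F_n+\mathcal F_n(\mathbf c')=1_{\tau\ge0}\,\chi_n^2f_1'(v)(G_n-\Pi G_n).
\]
Multiplication by $1_{\tau\ge0}$ is bounded on $H^{-1/4}$. So this function is at most $\Lambda^C\eps_n$ in $L^2$ and at most $\Lambda^CJ^{-1/4}\eps_n$ in $H^{-1}$. As $J$ is a large power of $\Lambda$, Lemma \ref{weak} gives
\begin{equation}\label{cancel}
[F_n+\mathcal F_n(\mathbf c')]_n=o(\eps_n).
\end{equation}
The remainder $\mathcal R=f(u_a+h)-f(u_a)-\sum F_n$ satisfies
\[
|\mathcal R|\lesssim\mm|h|+|h|^p.
\]
Outside the sets $\mathcal O_n$ this is Proposition \ref{full}(i). On $\mathcal O_n$ the remainder vanishes unless $|h|\ge\Lambda\ge|u_a|$. With $E_n$ from Proposition \ref{full} we put
\[
h'=-\Box^{-1}\Big(\sum_n\big(E_n+F_n+\mathcal F_n(\mathbf c')\big)+\mathcal R\Big).
\]

We claim that $(h',\mathbf c')\in\mathcal K$. The values of $h'$ for $s\le s_{n+1}$ depend only on the source there. By \eqref{lin1}, \eqref{cancel} and $\||h|^p\|_{4/3}\le\eps_*^{p-1}\|h\|_4$,
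\[
\|h'1_{s\le s_{n+1}}\|_\XX\le\sum_{n'\le n}o(\eps_{n'})L_{n'}^\mu+C(\eps_0+\eps_*^{p-1})\eps_nL_n^\mu.
\]
The sequence $\eps_nL_n^\mu$ grows geometrically, so \eqref{K1} holds for $h'$ if $\eps_*$ is small and $n_0$ is large. By positivity of $\Box^{-1}$ we have $|h'|\le H'$, where
\[
H'=\sum_n\big|\Box^{-1}(E_n+F_n+\mathcal F_n(\mathbf c'))\big|+C\Box^{-1}(\mm|h|+H^p).
\]
Lemma \ref{box}(b),(d) and Proposition \ref{full}(iii) give
\[
\|H'\|_\BB\le\sum_n\eps_n+C\sum_B(c_Bl_B)^{1/2}r_B^{-\mu}\|\mm^{1/2}h\|_{L^2(B)}+C\eps_*^p\le\sum_n\eps_n+C\eps_0+C\eps_*^p\le\eps_*.
\]
This proves the claim.

The past of a compact set meets $\{\tau\ge0,\,s\ge0\}$ in a compact set, so only finitely many stages matter locally. On $\mathcal K$, convergence in $L^1_{\rm loc}$ implies convergence in $L^p_{\rm loc}$, by \eqref{K2}. Hence the map $(h,\mathbf c)\mapsto(h',\mathbf c')$ is continuous. Its sources are bounded in $L^{4/3}_{\rm loc}$, and $\Box^{-1}$ is compact from this space to $L^1_{\rm loc}$. The Schauder--Tychonoff theorem gives a fixed point. For it, $u=u_a+h$ solves $\Box u+f(u)=0$ in $\{\tau>0\}$. More precisely, with $g=u_a|_{\tau=0}$,
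\begin{equation}\label{goursat}
(u-g)1_{\tau\ge0}=\Box^{-1}\big(1_{\tau\ge0}(\Delta_yg-f(u))\big),\qquad u\in L^{2(p-1)}_{\rm loc}.
\end{equation}

\subsection{Proof of Finite Energy}

The function $g$ is smooth and vanishes near each plane $s=s_n$. Thus $g_n=g1_{s\le s_n}$ is smooth and compactly supported, and $\mathcal E(g_n)\le\mathcal E(g)\lesssim1$. The local theory in the energy space solves \eqref{goursat} with $g_n$ in place of $g$. The energy of this solution in $\{\tau\ge0\}$ at time $t$ equals the flux that has entered up to time $t$, so the solution exists for all $t\ge0$.

For large $t$ it vanishes on $\{\tau=0\}$, and its extension by zero is a solution of energy $\mathcal E(g_n)$. Solving backwards, we obtain a global solution $u^{(n)}$ of (CP1). By finite speed of propagation $u^{(n)}$ agrees in $\{\tau>0\}$ with the solution we started from.

On $\{\tau>0,\ s<s_n\}$ the difference of $u$ and $u^{(n)}$ satisfies a linear equation $e=\Box^{-1}(Ve)$ with $V\in L^2_{\rm loc}$ and $e\in L^4_{\rm loc}$. It vanishes by Lemma \ref{box}(c), applied on short time intervals. The $u^{(n)}$ have bounded energies and locally bounded Strichartz norms. A subsequence therefore converges in $L^p_{\rm loc}$ to a solution of (CP1) with energy $E\lesssim1$. This solution equals $u$ in $\{\tau>0\}$, and we call it $u$ again.

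\subsection{Proof of Non-scattering}

Take one channel and an interval of length $\simeq1/Q$ between the midpoint of the leg $\sI_n\sI'_n$ and its end, away from the crossing zones. Let $\chi_0(s)\ge0$ be a bump adapted to this interval. In the notation of \eqref{ideal} put
\[
\psi_n=\chi_0(s)\eta(X)\mathsf p(Y)\cos\big(\phi+\Theta(X)\big).
\]
In the units of stage $n$ the original derivative $\partial_t$ equals $\frac12\omega_n(\partial_\tau+\Gamma_n^{-2}\partial_s)$. Hence
\[
-\partial_t^2\psi_n=\frac14\omega_n^2\big(\psi_n+O(N^{-1/2})\big).
\]
By \eqref{ideal} and Proposition \ref{approx}(b), $\int v\psi_n\,dz\simeq AN/Q$. The contributions of $h$ and $v^\sharp$ are negligible by \eqref{K1} and Lemma \ref{control}. So is that of $D$, by \eqref{Dnear} and an integration by parts in $s$.

We return to the original variables and put $\Psi_n=\partial_t\psi_n$. This function has size $\omega_n$. It lives in a time interval $I_n$ of length $\simeq\omega_nL_n^2/Q$, and at each time in a set of volume $\simeq T_nL_n^2$. Therefore
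\[
\iint\partial_tu\,\Psi_n\,dx\,dt\simeq\omega_n^2AL_n^{-\gamma}|I_n|T_nL_n^2,\qquad\|\Psi_n\|_{L^1L^2}\simeq\omega_n|I_n|T_n^{1/2}L_n.
\]
The quotient of these quantities is $\simeq\omega_nAL_n^\mu T_n^{1/2}=1$ by \eqref{norm}. Moreover $\|\nabla_x\Psi_n\|_{L^1L^2}\lesssim\omega_n\|\Psi_n\|_{L^1L^2}$. Since $E\lesssim1$, the frequencies $|\xi|\ge C\omega_n$ contribute at most half of the integral if $C$ is large. Hence there is $t_n\in I_n$ with
\[
\int_{|\xi|\le C\omega_n}|\widehat{\partial_tu}(\xi,t_n)|^2d\xi\gtrsim1\gtrsim E.
\]
By \eqref{norm} we have $t_n\simeq S\omega_nL_n^2=\omega_n^{-\frac2{p-3}+o(1)}$. This proves (b) for our solution.

The energy of a free wave at frequencies $|\xi|\le C\omega_n$ does not depend on time and tends to zero as $n\to\infty$. So (b) implies (a). Finally, the rescaling $u\mapsto L^{-\gamma}u(x/L,t/L)$ multiplies the energy by $L^{1-2\gamma}$, where $1-2\gamma\ne0$, and it preserves (a) and (b). Every value of $E$ is therefore attained, and Theorem \ref{main} is proved. \qed

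\end{document}
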